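\documentclass[11pt]{amsart}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}
\usepackage{amssymb}
\usepackage{enumerate}
\swapnumbers

\def\re{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\La{\Lambda}
\def\Ga{\Gamma}
\def\la{\lambda}
\def\ga{\gamma}
\def\ve{\varepsilon}
\def\om{\omega}
\def\cE{{\mathcal E}}
\def\cB{{\mathcal B}}
\def\cL{{\mathcal L}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\cV{{\mathcal V}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\intr}{int}
\renewcommand{\proofname}{{\bf Proof}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}

\title[Trapped branches]{Trapped Stable Branches and Tresser's Conjecture}
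\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip +3pt

\begin{abstract}
Let $2\le r<\infty$ and let $(f_a)$ be a $C^r$ generic family of area contracting
embeddings of the disk, with any finite number of parameters. We prove that every
map $f_a$ is mildly dissipative. With the work of Crovisier, Pujals and Tresser this
gives Tresser's conjecture in such families: on the boundary of positive entropy the
periods form finitely many doubling cascades, at least one, up to a finite set.
The proof uses a dissipative form of the accumulation lemma and a random perturbation
which removes stable arcs from the attractor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Smooth maps of the interval pass from zero to positive entropy through period doubling.
{\it Tresser's conjecture} (see \cite{CPT}, \cite{GT}) predicts the same for orientation
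preserving, area contracting $C^r$ embeddings of the disk, $r>1$: generically, for a map on
the boundary of positive entropy, the periods form a cascade $m,2m,4m,\ldots$ up to a
finite set.

Cascades for maps very close to one dimensional ones were studied by Gambaudo, van Strien
and Tresser~\cite{GST} and by de~Carvalho, Lyubich and Martens~\cite{CLM}. The most general
result is due to Crovisier, Pujals and Tresser~\cite{CPT}. They prove the conjecture,
allowing finitely many cascades, for the maps which are {\it mildly dissipative}. This means
that for every ergodic measure other than a hyperbolic sink, both branches of the stable
manifold of almost every point reach the boundary of the disk.

This hypothesis was introduced by Crovisier and Pujals~\cite{CP}, under the name of strong
dissipation. They verified it near one dimensional endomorphisms and for H\'enon maps with
Jacobian of modulus less than $\tfrac14$. It does not follow from the contraction of area:
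it fails when a stable branch of one saddle is an unstable branch of another. As far as we
know, it had not been shown to be even dense.

In Theorem~\ref{main} we prove that for $2\le r<\infty$ its failure has infinite codimension:
in a generic $C^r$ family with finitely many parameters, {\it all} the maps are mildly
dissipative. The Jacobian is only assumed to have modulus less than one. Families are needed
because the boundary of positive entropy is nowhere dense, so that a statement about generic
maps says nothing about it. We obtain Tresser's conjecture for all the boundary maps in a
generic family (Corollary~\ref{cor1}) and for a residual subset of the frontier of the maps
with robustly zero entropy (Corollary~\ref{cor2}). We also obtain a closing lemma: for every
map in a generic family, all invariant measures are supported in the closure of the periodic
points.

As in~\cite{CPT}, we get finitely many cascades and do not show that there is only one.
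We do not treat $r=\infty$ or $1<r<2$, and the theorem does not apply to a prescribed family
such as the H\'enon family.

The starting point is the accumulation lemma for area preserving maps, due to
Mather~\cite{Mat} and extended by Oliveira and Contreras~\cite{OC}. In the proof in~\cite{OC},
an arc of a branch with both ends in an invariant continuum cuts off a piece of a residual
domain, and the dynamics forces this piece to have zero area. In Proposition~\ref{acc} we apply
this idea to the branches contained in the attractor of an area contracting map, where the
argument becomes very short.

The usual obstacle to $C^r$ perturbations is that orbits come back to the support of the
perturbation. In Proposition~\ref{dich} we use the accumulation lemma to avoid it. If some
stable branch stays in the disk, then we find one which either belongs to a saddle and does not
accumulate on itself, or belongs to a measure with a zero exponent. This step also uses a
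crossing argument of Oliveira~\cite{Ol} and the covering trick in Brown's proof~\cite{Br1} of
the Cartwright--Littlewood theorem.

In both cases there are arcs of the branch whose return time is much longer than the logarithm of
the inverse of their size. The set of points which stay in the disk for that many backward
iterates has very small area, so a small random displacement takes the arc out of it.
In Proposition~\ref{random} we show that one random perturbation does this for all arcs and all
parameters. The scheme of discretizing the bad configurations and adding their probabilities is
in the spirit of Kaloshin and Hunt~\cite{KH}.

\section{Notation and definitions.}

Closure, interior and frontier are written $\cl$, $\intr$ and $\fr$. A {\it continuum} is a
non empty compact connected set. The {\it residual domains} of a compact set $K\subset\re^2$
are the components of $\re^2-K$.

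Let $D$ be the closed unit disk and fix an integer $2\le r<\infty$. Let $\cE^r$ be the set of
$C^r$ embeddings $f:D\to\intr D$ with $|\det Df|<1$. A {\it family} with $k\ge0$ parameters is a
$C^r$ map $[0,1]^k\times D\to\re^2$, $(a,z)\mapsto f_a(z)$, with $f_a\in\cE^r$ for all $a$.
With the $C^r$ topology, $\cE^r$ and the set of families are open subsets of Banach spaces.

We extend each $f\in\cE^r$ to a $C^r$ diffeomorphism of $\re^2\cup\{\infty\}$ fixing $\infty$.
The {\it attractor} is the compact invariant set
$$
\La=\textstyle\bigcap_{n\ge0}f^n(D)\subset\intr D .
$$
A continuum $K\subset \La$ is {\it periodic} if $f^n(K)=K$ for some $n\ge1$. Unless we say
otherwise, periodic points and invariant measures are taken in $D$, and hence in $\La$.

\subsection{Stable manifolds of measures.}\quad

Let $\mu$ be an ergodic probability with Lyapunov exponents $\la\le\chi$. Then $\la+\chi<0$.
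If $\chi<0$ then $\mu$ is carried by a hyperbolic sink. Otherwise $\la<0\le\chi$, and we use the
following facts from Pesin theory (see \cite{Ru}, \cite{Ka}, \cite{BP}).

\begin{enumerate}[(P1)]
\item For $\mu$-almost every $x$ the set
$$
W^s(x)=\{\,y:\limsup\nolimits_n\tfrac1n\log|f^n(y)-f^n(x)|<0\,\}
$$
is an injectively immersed $C^1$ line. Given a compact arc $I\subset W^s(x)$ and $\ga>0$, there
is $C$ such that $|Df^n\xi|\le Ce^{(\la+\ga)n}$ for all $n\ge0$ and all unit vectors $\xi$
tangent to $I$.

\item Every set of positive measure contains a compact set $P$ of positive measure, lying in the
interior of a parallelogram $R$, with these properties. Each $x\in P$ lies on an arc
$\sigma^s(x)\subset W^s(x)$ which is a graph joining the bottom and the top of $R$. These arcs
depend continuously on $x$, and any two are equal or disjoint. If $\chi>0$, each $x\in P$ also
lies on an arc $\sigma^u(x)$ joining the lateral sides of $R$, with
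$\diam f^{-n}(\sigma^u(x))\to0$. Any two of these are equal or disjoint, and each $\sigma^u$
meets each $\sigma^s$ exactly once.
\end{enumerate}

The arcs $\sigma^u(x)$ are in $\La$, because their backward iterates approach $\La$. If $\mu$ has
no atoms then every arc $\sigma^s(x)$ or $\sigma^u(x)$ has measure zero, because it has iterates
of arbitrarily small diameter.

The {\it stable branches} of $x$ are the two halves into which $x$ divides the line $W^s(x)$,
without the point $x$. The number of stable branches of $x$ contained in $D$ does not decrease
along orbits, so it is constant almost everywhere. We say that $\mu$ is {\it trapped} if this
constant is not zero. In that case the branches contained in $D$ have all their backward iterates
in $D$, and so they are contained in $\La$.

The map $f$ is {\it mildly dissipative} if no ergodic measure with $\chi\ge0$ is trapped. Then both
stable branches of almost every point reach $\partial D$, which is the condition in \cite{CP} and
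\cite{CPT}.

\subsection{Branches of periodic points.}\quad

Let $q$ be a periodic point which is not a hyperbolic sink, and let $F=f^n$, where $n$ is an even
multiple of the period. The eigenvalues of $DF(q)$ satisfy $0<\nu<1\le\nu'$. We call $q$ a
{\it saddle} if $\nu'>1$. By the reduction to a center manifold along the strong stable foliation
(\cite{HPS}, \cite{PT}), there are continuous coordinates centered at $q$ in which
\begin{equation}\label{model}
F(x,y)=(\varphi(x),\nu y),\qquad \varphi\text{ increasing},
\end{equation}
and the {\it axis} $\{x=0\}$ is a neighborhood of $q$ in $W^s(q)$. For a saddle we may take
instead $F(x,y)=(2x,y/2)$, by the Hartman--Grobman theorem.

The {\it sides} of $q$ are $\{x>0\}$ and $\{x<0\}$. A side is {\it repelling} if
$|\varphi(x)|>|x|$ on it for all small $x$. The forward $F$-iterates of a short segment of
$\{y=0\}$ issuing from $q$ in a repelling side form an {\it unstable branch} of $q$. There are at
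most two, and their union is the set of points $z\ne q$ with $F^{-j}(z)\to q$. Unstable branches
are contained in $\La$.

A {\it branch} will be a stable or unstable branch $B$ of a periodic point $q$. It is the image of
an injective continuous curve $B:\,]0,\infty[\,\to\re^2$ with $B(0^+)=q$, and $F$ acts on it as a
translation. If $B\subset\La$, its {\it limit set}
$$
\om(B)=\textstyle\bigcap_{T>0}\cl B([T,\infty[)
$$
and its closure $\cl B=\{q\}\cup B\cup\om(B)$ are periodic continua. We say that $B$ is
{\it recurrent} if $B\subset\om(B)$.

\section{The accumulation lemma in the attractor.}

In this section and the next one $f\in\cE^r$ is fixed. We begin with a classical observation.

\begin{Lemma}\label{nosep}\quad

A compact set $K\subset\La$ has no bounded residual domain. In particular $\La$ contains no
simple closed curve.
\end{Lemma}

\begin{proof}
The set $\re^2-f^n(D)$ is connected, unbounded and disjoint from $K$. So a bounded residual domain
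of $K$ is contained in $f^n(D)$ for every $n$. But the area of $f^n(D)$ tends to zero.
\end{proof}

\begin{Proposition}[The dissipative accumulation lemma]\label{acc}\quad

Let $K\subset\La$ be a periodic continuum and let $B\subset\La$ be a branch.
If $B$ meets $K$ then $B\subset K$.
\end{Proposition}

\begin{proof}
Take an iterate $F$ which preserves $B$ and $K$. The $F$-orbit of a point of $B\cap K$ goes to both
ends of $B$. Hence a point of $B-K$ would lie in a compact arc $\beta\subset B$ which meets $K$
exactly at its two endpoints. By Janiszewski's theorem \cite[\S61]{Ku}, the union of two plane
continua with disconnected intersection separates the plane. So $K\cup\beta$ would contradict
Lemma~\ref{nosep}.
\end{proof}

\begin{Corollary}\label{rec}\quad

If a branch $B\subset\La$ meets $f^l(\om(B))$ for some $l\in\Z$, then $B$ is recurrent.
\end{Corollary}

\begin{proof}
By Proposition~\ref{acc}, $B\subset f^l(\om(B))$. Thus
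$\om(B)\subset f^l(\om(B))\subset f^{2l}(\om(B))\subset\cdots$. This sequence is periodic, so all
its terms are equal.
\end{proof}

The next proof uses the first entry argument of Oliveira~\cite{Ol}.

\begin{Lemma}\label{four}\quad

No saddle has its four branches contained in $\La$ and recurrent.
\end{Lemma}

\begin{proof}
Suppose that $c$ is such a saddle. Its four branches are disjoint, since otherwise $\La$ would
contain a simple closed curve. Use coordinates on $[-2,2]^2$ in which $F(x,y)=(2x,y/2)$. The two
coordinate axes consist of $c$ and of an initial segment of each branch.

Let $L$ be a stable branch. Since it is recurrent, it has points off the axes arbitrarily near $c$.
Their forward iterates accumulate on a point of an unstable branch $\Ga$, and
Proposition~\ref{acc} gives $\Ga\subset\cl L$. We may assume that $\Ga$ begins with
$]0,2]\times\{0\}$. Points of $\Ga$ off the axes accumulate on $(\frac12,0)$. So, after changing
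the sign of $y$ if necessary, $\Ga$ meets the interior of
$$
Q=\{(x,y)\in[0,1]^2: xy\le\tfrac18\}.
$$
Then $L$ also meets the interior of $Q$.

Let $z$ and $z'$ be the first points of $\Ga$ and $L$, after their initial segments, which lie in
$Q$. They are not on the axes. The point $F^{-1}(z)$ precedes $z$ in $\Ga$, so $z=(x,y)$ must have
$y>\frac12$, and hence $x<\frac14$. In the same way $z'=(x',y')$ has $x'>\frac12$ and $y'<\frac14$.

Close the arc of $\Ga$ from $c$ to $z$ with the straight segment $[c,z]\subset Q$, and the arc of
$L$ from $c$ to $z'$ with $[c,z']\subset Q$. We get two simple closed curves which meet only at
$c$. Their four germs at $c$ are in the cyclic order $\Ga$, $[c,z']$, $[c,z]$, $L$. So the curves
cross at their only common point, which contradicts the Jordan curve theorem.
\end{proof}

\begin{Lemma}\label{hyp}\quad

An ergodic measure without atoms and with $\chi>0$ is not trapped.
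\end{Lemma}

\begin{proof}
Suppose that it is trapped and take $P$ as in (P2). We may assume that the upper half of
$\sigma^s(x)$ is in $\La$ for a set of points $x\in P$ of positive measure. Since single arcs have
measure zero, this set contains points $x_1,\ldots,x_4$ with distinct arcs $\sigma^s$ and distinct
arcs $\sigma^u$. Number them so that the arcs $\sigma^u(x_i)$ go from bottom to top. The upper
halves of $\sigma^s(x_1)$ and $\sigma^s(x_2)$ both meet $\sigma^u(x_3)$ and $\sigma^u(x_4)$. This
gives a simple closed curve in $\La$.
\end{proof}

\section{Trapped branches.}

The purpose of this section is to find a trapped branch which can be perturbed.

\begin{Proposition}\label{dich}\quad

If $f\in\cE^r$ is not mildly dissipative, then one of the following holds.
\begin{enumerate}[(i)]
\item There is a trapped ergodic measure with $\chi=0$.
\item Some saddle has a stable branch which is contained in $\La$ and is not recurrent.
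\end{enumerate}
\end{Proposition}

The proof takes the rest of the section. Assume that (i) and (ii) are false. By Lemma~\ref{hyp}
we have that
\begin{enumerate}[(H1)]
\item every trapped ergodic measure is carried by the orbit of a saddle;
\item every stable branch of a saddle which is contained in $\La$ is recurrent.
\end{enumerate}
Since $f$ is not mildly dissipative, some saddle $p$ has a stable branch in $\La$. Let $\cL$ be the
union of the finitely many iterates of this branch and let
$$
X=\cl\cL\subset\La .
$$
All the points of $\cL$ converge to the orbit of $p$. In particular $X$ contains no hyperbolic sink.

\begin{Claim}\label{squeeze}\quad

Let $S_1\supset S_2\supset\cdots$ be closed strips in a topological rectangle, each bounded by two
arcs which join the bottom and the top. Suppose that $\sigma=\bigcap_jS_j$ is also such an arc and
that all these arcs are disjoint from $\cL$. If points $z_j\in\cL\cap S_j$ converge to $x$, then
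$X$ contains the part of $\sigma$ between $x$ and one of its endpoints.
\end{Claim}

\begin{proof}
For large $j$ no branch in $\cL$ is contained in $S_j$. So an arc of $\cL\cap S_j$ joins $z_j$ to
the top or the bottom. A Hausdorff limit of these arcs is a continuum in $X\cap\sigma$ which
contains $x$ and an endpoint of $\sigma$.
\end{proof}

\begin{Claim}\label{per}\quad

Every non empty compact invariant subset of $X$ contains a periodic point.
\end{Claim}

\begin{proof}
Otherwise $X$ carries an ergodic measure $\mu$ without atoms. Take $P\subset X$ as in (P2), made of
points whose stable manifolds are disjoint from $\cL$. The arcs $\sigma^s(x)$ are linearly ordered,
and all but countably many are limits of the others from both sides. Each has measure zero. By
Claim~\ref{squeeze}, for almost every $x\in P$ one half of $\sigma^s(x)$ is contained in $\La$.

By Poincar\'e recurrence, almost every $x\in P$ has a stable branch $B$ such that $f^n(B)$ begins
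with one of these halves for infinitely many $n>0$. The lengths of the halves are bounded below,
while by (P1) the length of the $n$-th iterate of any initial arc of $B$ tends to zero. Therefore
$B\subset\La$ and $\mu$ is trapped. This contradicts (H1).
\end{proof}

\begin{Claim}\label{side}\quad

Let $q\in X$ be periodic. If $\cL$ accumulates on $q$ from one side, then this side is repelling.
Hence, near $q$, the set $X$ lies in the union of the axis and the repelling sides.
\end{Claim}

\begin{proof}
This is clear for a saddle. If $q$ is not a saddle, take the chart \eqref{model} disjoint from the
orbit of $p$. Then no point of $\cL$ converges under $F$ to a fixed point in the chart.

Suppose that fixed points $(x_j,0)$ converge to $q$ from the given side. Apply Claim~\ref{squeeze}
to the strips between the axis and the verticals $\{x=x_j\}$. We obtain that half of the axis is in
$\La$. Then a whole stable branch of $q$ is in $\La$, contrary to (H1).

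So $\varphi$ has no fixed point near $0$ on this side. If the side were not repelling, its points
near $q$ would converge to $q$, and none of them would be in $\cL$.
\end{proof}

\begin{Claim}\label{unst}\quad

Let $K\subset X$ be a periodic continuum with more than one point and let $q\in K$ be periodic.
Then $K$ contains an unstable branch of $q$.
\end{Claim}

\begin{proof}
Choose $F$ in \eqref{model} with $F(K)=K$. Suppose that $K$ is contained in the axis near $q$. Since
$K$ has arbitrarily small non trivial subcontinua through $q$, it contains an initial segment of a
stable branch $B$ of $q$, and hence all of $B$. By (H1) and (H2), $B$ is recurrent. Then $B$ has
points off the axis arbitrarily near $q$, a contradiction.

So $K$ has points off the axis which converge to $q$. By Claim~\ref{side} they lie in repelling
sides, and therefore their forward iterates accumulate on a point of an unstable branch of $q$. This
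point is in $K$, and Proposition~\ref{acc} applies.
\end{proof}

Let $\cY$ be the collection of non empty compact invariant sets $Y\subset X$ such that every periodic
point of $Y$ has an unstable branch contained in $Y$. By Claim~\ref{unst}, the union of the iterates
of any non trivial periodic continuum in $X$ belongs to $\cY$. In particular $X\in\cY$. A periodic
point has at most two unstable branches, so the intersection of a chain in $\cY$ is in $\cY$. By
Zorn's lemma we can fix a minimal element $Y\in\cY$.

\begin{Claim}\label{minimal}\quad

Every unstable branch $\Ga\subset Y$ is recurrent.
\end{Claim}

\begin{proof}
Suppose first that $\om(\Ga)$ is a single point $q'$, which is then periodic. A tail of $\Ga$ is
forward invariant under an iterate of $f$ and stays near $q'$, so it does not meet the repelling sides
of $q'$. By Claim~\ref{side} it lies in the axis. Thus $\Ga$ is also a stable branch of $q'$. As a
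stable branch, its limit set is the periodic point at which $\Ga$ starts. So it is contained in $\La$
and is not recurrent, contrary to (H1) and (H2).

Therefore $\om(\Ga)$ is non trivial, and $\bigcup_lf^l(\om(\Ga))$ is an element of $\cY$ contained in
$Y$. By minimality it equals $Y$, so it contains $\Ga$. Now use Corollary~\ref{rec}.
\end{proof}

A {\it translation arc} for a homeomorphism $G$ of the plane is a simple arc $\alpha$ from a point $z$
to $G(z)$ with $\alpha\cap G(\alpha)=\{G(z)\}$. We use Brouwer's lemma (\cite{Br2}, \cite{Fa}): if $G$
preserves orientation and $G^j(\alpha)\cap\alpha\ne\emptyset$ for some translation arc $\alpha$ and
some $j\ge2$, then there is a simple closed curve, free of fixed points, along which $G$ has index $1$.

\begin{Claim}\label{flip}\quad

The set $Y$ contains a saddle $c$ whose stable branches are in $\La$ and whose unstable branches are
exchanged by an iterate of $f$.
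\end{Claim}

\begin{proof}
By Claim~\ref{per}, $Y$ contains an unstable branch $\Ga$, which is recurrent by Claim~\ref{minimal}.
By Proposition~\ref{acc}, $\Ga\subset\cl L$ for one of the branches $L$ in $\cL$. Let $F$ be an even
iterate of $f$ which preserves $\Ga$ and $L$. Let $E$ be the set of all fixed points of $F$ in $\re^2$,
except the hyperbolic saddles at which $DF$ has positive eigenvalues. These saddles are isolated fixed
points, so $E$ is closed.

Suppose that the claim is false. Then both stable branches of every $q\in E\cap\cl\Ga$ leave $D$. If $q$
is not a saddle, this is (H1). If $q$ is a saddle, then $F$ exchanges its two stable branches and its two
unstable branches, and we use our supposition.

{\it Step 1. There is a point $z\in\Ga$ with a neighborhood $O$ such that every loop made of an arc of
$\Ga$ and a path in $O$ is contractible in $\re^2-E$.}

For $q\in E\cap\cl\Ga$, follow both stable branches until they first reach $\partial D$. We get an arc
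$\sigma_q$, disjoint from $L$, which divides $\intr D$ into two domains. One of them contains $L$. Call
the other one $\Delta_q$. Then $\Delta_q\cap\Ga=\emptyset$. By Claim~\ref{side}, the side of $q$ which
faces $L$ has no fixed points near $q$. So $q$ has an open neighborhood $V_q$ with
$E\cap V_q\subset\cl\Delta_q$. Choose $q_1,\ldots,q_l$ such that the sets $V_{q_i}$ cover $E\cap\cl\Ga$.

The compact set $(E\cap D)-\bigcup_iV_{q_i}$ lies in $\re^2-\cl\Ga$, which is connected by
Lemma~\ref{nosep}. So it is contained in a continuum $T\subset\re^2-\cl\Ga$ which has a point outside $D$.
The set
$$
M=T\cup\Delta_{q_1}\cup\cdots\cup\Delta_{q_l}\cup(\re^2-\intr D)
$$
is connected, unbounded and disjoint from $\Ga$, and $E\subset\cl M$.

We have $\Ga\cap\cl M\subset\bigcup_i\sigma_{q_i}$, and the arcs $\sigma_{q_i}$ are compact and disjoint.
If $\Ga$ were contained in one of them, then $\om(\Ga)$ would be a point. Hence there is
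$z\in\Ga-\cl M$. Let $O$ be a closed disk around $z$ disjoint from $\cl M$.

A loop $\ell$ as in the statement is disjoint from $M\cup E$. So $E$ lies in the unbounded residual domain
of $\ell$. The complement of this domain is a non separating continuum, disjoint from the closed set $E$.
It has a simply connected neighborhood in $\re^2-E$, in which $\ell$ is contractible.

{\it Step 2. A contradiction with Brouwer's lemma.}

Let $\alpha\subset\Ga$ be an arc from a point to its image under $F$, with $z$ in its interior. Replace $O$
by a smaller topological disk around $z$ such that $O\cap\alpha$ is a crosscut of $O$,
$F(O)\cap(\alpha\cup O)=\emptyset$ and $O\cap F(\alpha)=\emptyset$. Since $\Ga$ is recurrent, there is
$w\in F^j(\alpha)\cap\intr O$ with $j\ge2$.

The component of $\re^2-E$ which contains $\Ga$ is invariant under $F$, and its universal cover is a plane.
Lift $\Ga$ to a curve $\tilde\Ga$, and let $\tilde\alpha$, $\tilde z$, $\tilde w$ be the corresponding lifts
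in $\tilde\Ga$. Let $G$ be the lift of $F$ which preserves $\tilde\Ga$ and let $\tilde O$ be the lift of $O$
which contains $\tilde z$. By Step 1, $\tilde w\in\intr\tilde O$.

Modify $\tilde\alpha$ inside $\tilde O$ to obtain a simple arc $\alpha'$, with the same endpoints, which
contains both $\tilde w$ and $G^{-j}(\tilde w)$. By the choice of $O$, $\alpha'$ is a translation arc for
$G$, and it meets $G^j(\alpha')$. So there is a simple closed curve of index $1$. But every fixed point of
$G$ lies over a saddle with positive eigenvalues, so it is isolated and has index $-1$. This is a
contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{dich}}]
Let $c$ be given by Claim~\ref{flip}. Since $Y\in\cY$, it contains one unstable branch of $c$, and by
invariance it contains both. They are recurrent by Claim~\ref{minimal}. The stable branches of $c$ are in
$\La$ and are recurrent by (H2). This contradicts Lemma~\ref{four}.
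\end{proof}

\section{Test arcs.}

We now turn the two cases of Proposition~\ref{dich} into a single quantitative condition.

Let $u,v,\kappa>0$ be real numbers and let $m,N\ge1$ be integers. Write
$$
\ve=e^{-\kappa N},\qquad \eta=e^{-uN},\qquad s=e^{-vN}.
$$
Let $(e_1,e_2)$ be the canonical basis of $\re^2$, in either order. Consider a graph
$$
J=\{\,\psi(y)\,e_1+y\,e_2\;:\;j\ve\le y\le(j+5m)\ve\,\},
$$
where $j\in\Z$ and $\psi$ is $2$-Lipschitz. We call $y$ the {\it height}. Put
$J^\eta=\bigcup_{|t|\le\eta}(J+te_1)$. We say that $J$ is a {\it test arc} for $f$, of {\it order} $N$ and
{\it type} $(u,v,\kappa,m)$, if
\begin{enumerate}[(T1)]
\item $J\subset\La$ and $J^\eta\subset D$;
\item $\dist(f^{-i}(J),J)\ge3\ve$ and $\dist(f^i(J^\eta),J)\ge3\ve$ for $1\le i\le N$;
\item $\diam f^N(J)\le s$;
\item $|f^N(w\pm\eta e_1)-f^N(w)|\ge4s$ for all $w\in J$.
\end{enumerate}

\begin{Lemma}\label{closed}\quad

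The maps which have a test arc of a given order and type form a closed subset of $\cE^r$.
\end{Lemma}

\begin{proof}
Let $f_n\to f$ have test arcs $J_n$. Along a subsequence the basis and $j$ are constant and the functions
$\psi_n$ converge uniformly. A limit of backward orbits of the maps $f_n$ in $D$ is a backward orbit of $f$
in $D$. So (T1)--(T4) pass to the limit.
\end{proof}

\subsection{Existence of test arcs.}\quad

\begin{Proposition}\label{exist}\quad

If $f\in\cE^r$ is not mildly dissipative, there are rational numbers $u,v>0$ such that, for every $\kappa>0$
and every $m$, $f$ has test arcs of type $(u,v,\kappa,m)$ of all sufficiently large orders.
\end{Proposition}

\begin{proof}
In case (i) of Proposition~\ref{dich}, let $\mu$ be the trapped measure, $x$ a typical point and $L\subset\La$
a stable branch of $x$. In case (ii), let $x$ be the saddle, $\mu$ the measure on its orbit and $L$ the non
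recurrent branch. Choose rational numbers with
$$
0<u-\chi<v<|\la| .
$$
Given $\kappa$ and $m$, choose $\ga>0$ with
$$
6\ga<\min\{\,u-\chi,\ v-(u-\chi),\ |\la|-v,\ \kappa\,\}.
$$
Let $I\subset L$ be a compact arc which is a $2$-Lipschitz graph over one of the coordinate axes. It will be
made smaller in Step 3, independently of $N$. All the estimates below are for large $N$.

{\it Step 1. Derivatives near $I$.}

Choose $n_0$ such that $\phi=\frac1{n_0}\log\|Df^{n_0}\|$ satisfies $\int\phi\,d\mu<\chi+\ga/3$. By
subadditivity there is $C$ such that
$$
\log\|Df^n(z)\|\le C+\textstyle\sum_{l=0}^{n-1}\phi(f^l(z))\qquad\text{for all }z\in D,\ n\ge0 .
$$
Choose $\varrho>0$ such that $\phi$ varies by less than $\ga/3$ between points at distance at most $2\varrho$.
The arc $f^l(I)$ is within $\varrho$ of $f^l(x)$ for all but finitely many $l\ge0$. By Birkhoff's theorem,
$$
\max\nolimits_{n\le N}\big|\textstyle\sum_{l<n}\phi(f^l(x))-n\int\phi\,d\mu\big|=o(N).
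$$
Therefore, if $w\in I$, $0\le i\le n\le N$ and $|f^l(z)-f^l(w)|\le\varrho$ for $0\le l<n$, then
\begin{equation}\label{der}
\|Df^{n-i}(f^i(z))\|\le e^{\chi(n-i)+\ga N}.
\end{equation}

Suppose that $w\in I$ and $|z-w|\le e^{-(\chi+2\ga)N}$. By induction on $n$, applying \eqref{der} to the points
of the segment $[w,z]$, we get
\begin{equation}\label{shadow}
|f^n(z)-f^n(w)|\le e^{-\ga N}<\varrho\qquad\text{for }0\le n\le N .
\end{equation}
So \eqref{der} holds for all such $z$, and the chain rule gives
\begin{equation}\label{der2}
\|D^2f^N(z)\|\le C\sum_{i<N}\|Df^{N-1-i}(f^{i+1}(z))\|\,\|Df^i(z)\|^2\le CNe^{(2\chi+3\ga)N}.
\end{equation}

{\it Step 2. Every subarc $J\subset I$ satisfies {\rm(T1)}, {\rm(T3)} and {\rm(T4)}.}

Condition (T1) holds because $L\subset\La\subset\intr D$. Condition (T3) follows from (P1) and $v<|\la|-\ga$.

Let $\xi$ be a unit vector tangent to $I$ at $w$. Then $|\det(e_1,\xi)|\ge1/\sqrt5$ and
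$|Df^N\xi|\le Ce^{(\la+\ga)N}$. The orbit of $w$ is asymptotic to that of $x$, so
$|\det Df^N(w)|=e^{(\la+\chi)N+o(N)}$, uniformly on $I$. It follows that
$$
|Df^N(w)\,e_1|\ge e^{(\chi-2\ga)N}.
$$
Since $u-\chi>6\ga$, by \eqref{der2} we have $\eta\,\|D^2f^N\|\le CNe^{(\chi-3\ga)N}$ on the segment from
$w-\eta e_1$ to $w+\eta e_1$. Taylor's formula gives
$$
|f^N(w\pm\eta e_1)-f^N(w)|\ge\tfrac12\,\eta\,e^{(\chi-2\ga)N}\ge4s .
$$

{\it Step 3. The choice of $J$ satisfying {\rm(T2)}.}

In case (ii) take $I$ so short that it is disjoint from all its other iterates. Its forward iterates converge to
the orbit of $x$. Its backward iterates accumulate only on $\bigcup_lf^l(\om(L))$, which is disjoint from $L$ by
Corollary~\ref{rec}. So $\bigcup_{i\ne0}f^i(I)$ is at positive distance from $I$. By \eqref{shadow}, any subarc
$J\subset I$ over an interval $[j\ve,(j+5m)\ve]$ satisfies (T2).

In case (i) we have $\chi=0$. By (P1) there is $i_0$ such that, for every subarc of $I$, the sum of the lengths of
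its iterates with $i>i_0$ is at most a quarter of the length of its interval of heights. The branch $L$ contains no
periodic point, so we can shorten $I$ until $f^i(I)\cap I=\emptyset$ for $1\le i\le i_0$. Let $H$ be the length of
its interval of heights.

Let $U$ be the closed $e^{-2\ga N}$-neighborhood of $I$. It contains all the points within $\max\{3\ve,\eta\}$ of
$I$. By \eqref{shadow}, $f^i(U)$ is within $e^{-\ga N}$ of $f^i(I)$ for $0\le i\le N$. For each $i_0<i\le N$,
discard the heights of the points within $2e^{-\ga N}$ of $f^i(I)$. We discard at most $N$ intervals, of total
length at most $H/4+4Ne^{-\ga N}<H/2$. There remains an interval of length at least $H/(2N+2)$, and it contains an
interval $[j\ve,(j+5m)\ve]$. The subarc $J$ over it satisfies
$$
\dist(f^i(U),J)\ge e^{-\ga N}\ge3\ve\qquad\text{for }1\le i\le N .
$$
This gives the second inequality in (T2). It also gives $f^{-i}(J)\cap U=\emptyset$, which implies the first one.
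\end{proof}

\subsection{Removal of test arcs in a family.}\quad

We say that $f\in\cE^r$ is {\it $A$-bounded} if, for all $z,z'\in D$,
$$
A^{-1}|z-z'|\le|f(z)-f(z')|\le A|z-z'|,\qquad |\det Df(z)|\le e^{-1/A},
$$
and $\dist(f(D),\partial D)\ge A^{-1}$. This is a closed condition, and every $f\in\cE^r$ satisfies it for large
$A$. For such a map the distance from $f^n(D)$ to $f^{n-1}(\partial D)=\fr f^{n-1}(D)$ is at least $A^{-n}$. Hence
\begin{equation}\label{area}
\operatorname{area}\{\,z:\dist(z,f^n(D))<A^{-n}\,\}\le\operatorname{area}f^{n-1}(D)\le\pi e^{-(n-1)/A}.
\end{equation}

Fix the number $k$ of parameters. Given $A\ge4$ and $u,v>0$, put
\begin{equation}\label{const}
\theta=\min\Big\{1,\frac u{2\log A}\Big\},\qquad
\kappa=\frac\theta{4rA},\qquad
b=1+(k+1)\big(\log(2A)+u+v\big),
\end{equation}
and let $m$ be the least integer larger than $3Ab/\theta$. Let $\cB(A,u,v,N_0)$ be the set of $(A/2)$-bounded maps
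which have test arcs of type $(u,v,\kappa,m)$ of every order $N\ge N_0$. By Lemma~\ref{closed} it is closed in
$\cE^r$.

\begin{Proposition}\label{random}\quad

Every family with $k$ parameters is a $C^r$ limit of families with no member in $\cB(A,u,v,N_0)$.
\end{Proposition}

\begin{proof}
Let $(f_a)$ be a family and let $\cV$ be a neighborhood of it. The order $N\ge N_0$ will be large.

{\it Step 1. The random perturbation.}

Let $\beta:\re^2\to[0,1]$ be smooth, with $\beta(z)=1$ for $|z|\le1$ and $\beta(z)=0$ for $|z|\ge2$. For each point
$c$ of the grid $\ve\Z^2\cap2D$ take a vector $t_c\in\re^2$ with $|t_c|\le\delta\ve^r$, and define
$$
h_t(z)=z+\sum\nolimits_c\beta\big((z-c)/\ve\big)\,t_c .
$$
At most $25$ terms are non zero at any point. So $\|h_t-\mathrm{id}\|_{C^r}\le C\delta$, with $C$ independent of
$\ve\le 1$. Fix $\delta>0$, independent of $N$, so small that:
\begin{itemize}
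\item $|h_t(z)-z|\le\ve/10$ and the family $(h_t\circ f_a)$ is in $\cV$, for all $t$;
\item if $h_t\circ f_a$ is $(A/2)$-bounded for one $t$, then $h_{t'}\circ f_a$ is $A$-bounded for all $t'$.
\end{itemize}
Choose the vectors $t_c$ independently, with uniform distribution in the disk of radius $\delta\ve^r$.

A {\it configuration} is a triple $(t,a,J)$ such that $h_t\circ f_a$ is $(A/2)$-bounded and $J$ is a test arc for it,
of order $N$ and type $(u,v,\kappa,m)$. It is enough to show that the probability that $t$ belongs to a configuration
is less than one.

{\it Step 2. Labels.}

Let $\rho=(2A)^{-N}\eta s$, and note that $\rho\le\ve$. Fix a $\rho$-dense subset of $[0,1]^k$ with $O(\rho^{-k})$
points. For a configuration $(t,a,J)$ and $0\le i\le m$, let $w_i$ be the point of $J$ at height $(j+5i)\ve$.
A {\it label} of the configuration consists of:
\begin{itemize}
\item the order of the basis and the integer $j$;
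\item a point of the $\rho$-dense set within $\rho$ of $a$;
\item a point of $\rho\Z$ within $\rho$ of $\psi(j\ve)$;
\item grid points $c_1,\ldots,c_m$ with $|c_i-w_i|\le\ve/2$.
\end{itemize}
Every configuration has a label. The point $c_i$ has the same height as $w_i$, so the points $c_i$ are at mutual
distances at least $5\ve$. Once the first three items are given, the Lipschitz condition leaves a number of choices for
the last one which is bounded in terms of $m$. So there are at most $C\ve^{-1}\rho^{-k-1}\le Ce^{bN}$ labels, with $C$
independent of $N$.

Fix a label. The set of $t$ which belong to a configuration with this label is closed, as in Lemma~\ref{closed}. To
estimate its probability, fix also all the vectors $t_c$ with $c\notin\{c_1,\ldots,c_m\}$. Let $t^0$ be obtained by
setting $t_{c_1}=\cdots=t_{c_m}=0$ and let
$$
G_a=h_{t^0}\circ f_a .
$$
In Steps 3 to 5 all the configurations have this label and these fixed vectors. For their parameters $a$, the maps $G_a$
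are $A$-bounded.

{\it Step 3. The orbit of $w_i$ feels the free vectors only once.}

Let $(t,a,J)$ be a configuration and write $g=h_t\circ f_a$. If $\dist(g(z),J)\ge3\ve$, then
$|f_a(z)-c_i|\ge3\ve-\frac\ve{10}-\frac\ve2>2\ve$ for every $i$, and so $g(z)=G_a(z)$. By (T2),
\begin{equation}\label{forw}
g^N=G_a^N\quad\text{on }J^\eta .
\end{equation}
If $g(z)=w_i$ with $1\le i\le m$, then $f_a(z)$ is within $\ve$ of $c_i$, and at distance more than $2\ve$ from the other
points $c_{i'}$. So $w_i=G_a(z)+t_{c_i}$. Applying (T2) to the backward orbit of $w_i$, which stays in $D$ by (T1), we get
\begin{equation}\label{back}
w_i-t_{c_i}\in G_a^n(D)\qquad\text{for }1\le n\le N,\quad1\le i\le m .
\end{equation}

{\it Step 4. The label determines the arc up to an error $\eta$.}

Let $(t,a,J)$ and $(t^*,a^*,J^*)$ be two configurations. Then $|a-a^*|\le2\rho$. The family is Lipschitz in the parameter,
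so for $|z-z^*|\le2\rho$ and $n\le N$ we have
\begin{equation}\label{lip}
|G_a^n(z)-G_{a^*}^n(z^*)|\le2\rho\,A^N(1+CN)\le\tfrac12\min\{\eta,s\}.
\end{equation}
At the lowest height, $|w_0-w_0^*|\le2\rho<\eta$. Suppose that at some height the points $w\in J$ and $w^*\in J^*$ satisfy
$w^*=w\pm\eta e_1$. Go from $G_a^N(w^*)$ to $G_a^N(w)$ through the points $G_{a^*}^N(w^*)$, $G_{a^*}^N(w_0^*)$ and
$G_a^N(w_0)$. By \eqref{lip}, \eqref{forw} and (T3),
$$
|G_a^N(w^*)-G_a^N(w)|\le\tfrac s2+s+\tfrac s2+s=3s .
$$
By \eqref{forw} this contradicts (T4). So by continuity $|\psi-\psi^*|<\eta$ at all heights. In particular
\begin{equation}\label{close}
|w_i-w_i^*|<\eta\qquad\text{for }1\le i\le m .
\end{equation}

{\it Step 5. The probability.}

If there are configurations, fix one of them, $(t^*,a^*,J^*)$. Let $n=\lfloor\theta N\rfloor$. Then
$A^{-n}\ge e^{-uN/2}>2\eta$. By \eqref{back}, \eqref{lip} and \eqref{close}, every configuration $(t,a,J)$ satisfies
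$$
\dist\big(w_i^*-t_{c_i},\,G_{a^*}^n(D)\big)<A^{-n}\qquad\text{for }1\le i\le m .
$$
The $i$-th condition involves only the random vector $t_{c_i}$. By \eqref{area} and \eqref{const}, its probability is at most
$$
\delta^{-2}\ve^{-2r}e^{-(n-1)/A}=\delta^{-2}e^{\theta N/(2A)}e^{-(n-1)/A}\le e^{-\theta N/(3A)} .
$$
The $m$ conditions are independent. Integrate over the fixed vectors and add over the labels. The probability that $t$ belongs
to a configuration is at most
$$
C\,e^{bN}e^{-m\theta N/(3A)} .
$$
By the choice of $m$, this tends to zero as $N\to\infty$.
\end{proof}

\section{Tresser's conjecture.}

\begin{Theorem}[Mild dissipation in generic families]\label{main}\quad

Let $2\le r<\infty$ and $k\ge0$. The maps in $\cE^r$ which are not mildly dissipative are contained in a countable union of
closed sets, each of which is avoided by an open and dense set of families with $k$ parameters.

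In particular, for a residual set of $C^r$ families $(f_a)$, the map $f_a$ is mildly dissipative for every $a\in[0,1]^k$.
\end{Theorem}

\begin{proof}
Consider the closed sets $\cB(A,u,v,N_0)$ with $A\ge4$ and $N_0\ge 1$ integers and $u,v>0$ rational. Suppose that $f$ is not
mildly dissipative. Take $u$ and $v$ from Proposition~\ref{exist}, and $A$ such that $f$ is $(A/2)$-bounded. These numbers
determine $\kappa$ and $m$, and Proposition~\ref{exist} gives $N_0$ with $f\in\cB(A,u,v,N_0)$.

The families which avoid one of these sets form an open set, because $[0,1]^k$ is compact. This set is dense by
Proposition~\ref{random}.
\end{proof}

We combine this theorem with the following known results.

\begin{Theorem}[Crovisier and Pujals \cite{CP}; Crovisier, Pujals and Tresser \cite{CPT}]\label{known}\quad

Let $f\in\cE^r$ be mildly dissipative.
\begin{enumerate}
\item The support of every invariant probability is contained in the closure of the periodic points.
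\item If $f$ preserves orientation and has zero topological entropy, then there are finite sets $P_0$ and $M$ of positive
integers such that the set of periods of $f$ is
\begin{equation}\label{periods}
P_0\cup\{\,n\,2^j\;:\;n\in M,\ j\ge0\,\}.
\end{equation}
If moreover $f$ is a limit of mildly dissipative maps with positive entropy, then $M\ne\emptyset$.
\end{enumerate}
\end{Theorem}

By Katok~\cite{Ka}, a map in $\cE^r$ with positive entropy has a horseshoe, so positive entropy is an open condition. By
Theorem~\ref{main} with $k=0$, the mildly dissipative maps are dense. Therefore a map on the boundary of positive entropy has
zero entropy and is a limit of mildly dissipative maps with positive entropy. From Theorems~\ref{main} and~\ref{known} we
obtain:

\begin{Corollary}[Tresser's conjecture in generic families]\label{cor1}\quad

Let $2\le r<\infty$ and $k\ge0$. For a residual set of $C^r$ families $(f_a)$ of area contracting embeddings of the disk, the
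following holds for every $a\in[0,1]^k$.
\begin{enumerate}
\item Every invariant probability of $f_a$ is supported in the closure of its periodic points.
\item If $f_a$ preserves orientation and has zero entropy, then its set of periods has the form \eqref{periods}.
\item If $f_a$ preserves orientation and is on the boundary of positive entropy, then its set of periods has the form
\eqref{periods} with $M\ne\emptyset$.
\end{enumerate}
\end{Corollary}

Genericity can also be understood inside the boundary. Let $\cZ$ be the interior in $\cE^r$ of the set of orientation
preserving maps with zero entropy. Its frontier $\fr\cZ$ in $\cE^r$ is a Baire space, and it is contained in the boundary of
positive entropy.

\begin{Corollary}\label{cor2}\quad

Let $2\le r<\infty$. The maps in a residual subset of $\fr\cZ$ are mildly dissipative, and their sets of periods have the form
\eqref{periods} with $M\ne\emptyset$.
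\end{Corollary}

\begin{proof}
Let $\cB$ be one of the closed sets in Theorem~\ref{main} for $k=1$. By Theorem~\ref{known}, it is enough to show that
$\cB\cap\fr\cZ$ has empty interior in $\fr\cZ$. Let $\cV\subset\cE^r$ be an open ball which meets $\fr\cZ$. It contains a map in
$\cZ$ and a map with positive entropy. Join them by a segment and perturb this family so that it avoids $\cB$. The new family is
still in $\cV$, starts in $\cZ$ and ends outside $\cZ$. So it contains a map in $(\cV\cap\fr\cZ)-\cB$.
\end{proof}

\end{document}
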